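\documentclass[12pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}

\title[A short proof of periodicity from $P_\eta(k,n)\le kn$]
{A Product without Annihilators and \\ a Short Proof of Periodicity of \\
Configurations with $P_\eta(k,n)\le kn$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
According to Nivat's conjecture, a colouring $\eta$ of $\Z^2$ with at most
$kn$ patterns of size $k\times n$ has a period. Colle and Garibaldi proved
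this for $k\le4$, and proofs for all $k$ have since been announced. We give
a short, self-contained proof that applies to every finite convex window.
It consists of one dimension count, and uses neither orbit closures nor an
induction on the window. The count rests on the following fact: if a
non-periodic configuration has a non-trivial annihilator, then a product of
two linear images of it, both read inside the Newton polygon of a common
divisor of its annihilators, has no non-trivial annihilator.
\end{abstract}

\maketitle

\section{Introduction and statement of results}
\label{sec:intro}

\subsection{Background and motivation}

Fix a finite alphabet $\mathcal A$. The group $\Z^2$ acts on
\emph{configurations} $\eta\in\mathcal A^{\Z^2}$ by
$(T^u\eta)_g=\eta_{g+u}$. A \emph{period} of $\eta$ is a vector $h\ne0$
with $T^h\eta=\eta$. We call $\eta$ \emph{periodic} if it has a period, and
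\emph{fully periodic} if it has two linearly independent ones. For a finite
non-empty set $\mathcal S\subset\Z^2$, the \emph{complexity}
$P_\eta(\mathcal S)$ is the number of distinct patterns
$(T^g\eta)|_{\mathcal S}$, $g\in\Z^2$. We write $P_\eta(k,n)$ when
$\mathcal S$ is a $k\times n$ rectangle. The set $\mathcal S$ is
\emph{convex} if $\mathcal S=\Conv(\mathcal S)\cap\Z^2$.

A bi-infinite word with at most $n$ factors of length $n$ is periodic, as
Morse and Hedlund showed \cite{MH}. Nivat \cite{Nivat} proposed the planar
analogue.

\begin{conjecture}[Nivat, 1997]\label{conj:Nivat}
A configuration $\eta$ is periodic as soon as $P_\eta(k,n)\le kn$ holds
for one pair of positive integers $k,n$.
\end{conjecture}

\noindent
Sander and Tijdeman \cite{ST00} raised the same question for convex
windows.

\medskip\noindent\textit{Narrow rectangles and stronger bounds.}
The case $k=2$ is due to Sander and Tijdeman \cite{ST02}, and the case
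$k=3$ to Cyr and Kra \cite{CK16}. For arbitrary rectangles, periodicity was
obtained from the successively weaker bounds $kn/144$ \cite{EKM}, $kn/16$
\cite{QZ} and $kn/2$ \cite{CK15}. The last of these papers brought
nonexpansive directions and balanced sets into the subject.

\medskip\noindent\textit{Annihilators.}
Kari and Szabados \cite{KS} showed that an integer configuration of low
complexity is annihilated by a product of polynomials $T^h-1$, and
described a polynomial dividing all its annihilators. Szabados \cite{Sz}
then settled the conjecture for sums of two periodic configurations. The
lemmas of Section~\ref{sec:prelim} are versions of results of \cite{KS},
and we reprove them in the form needed here.

\medskip\noindent\textit{Width four.}
Colle and Garibaldi \cite{CG} proved Conjecture~\ref{conj:Nivat} for
$k\le4$. Building on \cite{Colle}, they find in the orbit closure of a
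counterexample a \emph{star configuration}, whose periodic components
modulo a prime are each fully periodic on two half-planes. They exclude it
by a case analysis of generating sets in a $4\times n$ rectangle.

\medskip\noindent\textit{The full conjecture.}
An AI-generated manuscript \cite{PCN} on the whole of
Conjecture~\ref{conj:Nivat} has a Lean formalisation, recorded in
\cite{Ilin}. It argues by induction on the window. Two points of the orbit
closure that agree on a half-plane supply a polynomial whose action
preserves low complexity on a smaller window, and the induction ends in the
two-component case, which needs its own combinatorial proof. The present
author also recalls a 2026 manuscript on the convex conjecture \cite{CNC}.
It reduces the problem to star configurations, and bounds their complexity
by counting affine and quadratic functions of a pattern with the help of a
zonotope. That scheme of counting is the one used in
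Section~\ref{sec:main}, and no credit is claimed for it. Both manuscripts
are described from memory, and no result of either is used.

\subsection{Main results}

Let $R$ be the ring of Laurent polynomials $f=\sum_u a_uT^u$, with
$u\in\Z^2$ and $a_u\in\C$. It acts on complex-valued configurations by
$(fx)_g=\sum_u a_ux_{g+u}$. Put $\Ann(x)=\{f\in R:fx=0\}$, and let the
\emph{Newton polygon} $\Newt(f)$ be the convex hull of
$\Supp(f)=\{u:a_u\ne0\}$. In this paper a \emph{binomial} is a polynomial
$T^v-\lambda$, where $v\in\Z^2$ is primitive and $\lambda$ is a root of
unity.

We first prove a structural statement, which involves no window.

\begin{theorem}[A product without annihilators]\label{thm:product}
Let $\eta\in\mathcal A^{\Z^2}$, with $\mathcal A\subset\Z$, be non-periodic
and annihilated by a non-zero polynomial with integer coefficients. Then
there are a product of binomials $\varphi$ and a configuration
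$\xi\in\C^{\Z^2}$ such that
\begin{enumerate}[label=(\roman*)]
\item $\varphi\eta$ is fully periodic, and $\varphi$ divides every $f\in R$
for which $f\eta$ is fully periodic;
\item $\xi=(f_1\eta)\odot(f_2\eta)$ for some $f_1,f_2\in R$ supported in
$\Newt(\varphi)$, where $\odot$ denotes the pointwise product;
\item $\Ann(\xi)=\{0\}$.
\end{enumerate}
\end{theorem}

From it we deduce the main theorem of \cite{CG}, with no restriction on the
width.

\begin{theorem}\label{thm:main}
Let $\eta\in\mathcal A^{\Z^2}$, and let $\mathcal S\subset\Z^2$ be finite,
non-empty and convex. If $P_\eta(\mathcal S)\le|\mathcal S|$, then $\eta$
is periodic. In particular, $\eta$ is periodic whenever
$P_\eta(k,n)\le kn$, for $k\le4$ as for every other $k$.
\end{theorem}

The idea is that the functions of an $\mathcal S$-pattern form a vector
space of dimension $P_\eta(\mathcal S)$. The affine functions would account
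for $|\mathcal S|+1$ dimensions, were it not for the linear relations that
$\eta$ satisfies. By (i), at most one dimension is lost for each lattice
translate of $\Newt(\varphi)$ that fits in the window. By (ii) and (iii),
each such translate also carries a translate of $\xi$, which gives one
dimension back.

Our contribution is the proof, and specifically Theorem~\ref{thm:product}.
It produces the quadratic function directly from $\eta$, so the passage to
star configurations disappears. So do the half-plane argument, the
induction on the window and the separate two-component theorem. Nothing is
assumed beyond linear algebra and elementary facts about polynomials.

Section~\ref{sec:prelim} contains three lemmas on annihilators.
Theorem~\ref{thm:product} is proved in Section~\ref{sec:product}, and
Theorem~\ref{thm:main} in Section~\ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}

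\subsection{Recurrences and periodicity}

A configuration $x\in\C^{\Z^2}$ is \emph{finitary} if it takes finitely
many values; then so is $fx$ for every $f\in R$. A configuration is fully
periodic exactly when its stabiliser has finite index in $\Z^2$. Hence the
fully periodic configurations form an $R$-module, and each of them has a
period in every rational direction.

\begin{lemma}\label{lem:recurrence}
Let $x$ be finitary, let $v\in\Z^2\setminus\{0\}$, and let $q\ne0$ be a
Laurent polynomial in one variable. If $q(T^v)x$ is fully periodic, then
$Nv$ is a period of $x$ for some $N\ge1$.
\end{lemma}

\begin{proof}
For some $M\ge1$ we have $(T^{Mv}-1)q(T^v)x=0$. So all the sequences
$(x_{g+jv})_{j\in\Z}$ satisfy one linear recurrence, of some order $d$,
which can be solved both forwards and backwards. Each sequence is therefore
determined by any $d$ consecutive terms. If $x$ takes $c$ values, two of
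any $c^d+1$ consecutive blocks of length $d$ coincide, so each sequence has
a period at most $c^d$. Take $N=(c^d)!$.
\end{proof}

\subsection{Binomials and their geometry}\label{subsec:binomials}

Let $b=T^v-\lambda$ be a binomial, and complete $v$ to a basis $v,v'$ of
$\Z^2$. Substituting $\lambda$ for $T^v$ shows that every $f\in R$ can be
written as
\begin{equation}\label{eq:division}
f=bq+r(T^{v'}),\qquad q\in R,\quad r\in\C[t^{\pm1}],
\end{equation}
and that $R/(b)\cong\C[t^{\pm1}]$. Thus $b$ is prime. Moreover, $b$ does
not divide $T^h-1$ when $h=iv+jv'$ with $j\ne0$, since the image of $T^h-1$
in the quotient is $\lambda^it^j-1\ne0$.

If $u$ and $u'$ are the first and last points of $\Supp(f)$ on a line
directed by $v$, then $u$ and $u'+v$ are the first and last points of
$\Supp(bf)$ on that line. Hence $\Newt(bf)=\Newt(f)+[0,v]$ for $f\ne0$. By
iteration, if $\varphi=\prod_i(T^{v_i}-\lambda_i)$ is a product of
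binomials and $f\ne0$, then
\begin{equation}\label{eq:newton}
\Newt(\varphi)=\sum_i\,[0,v_i]
\qquad\text{and}\qquad
\Newt(\varphi f)=\Newt(f)+\Newt(\varphi).
\end{equation}

\subsection{Annihilators and their common divisor}

\begin{lemma}[Kari and Szabados \cite{KS}]\label{lem:KS}
If a finitary configuration $\eta\in\Z^{\Z^2}$ is annihilated by a non-zero
polynomial with integer coefficients, then it is annihilated by a product
of binomials.
\end{lemma}

\begin{proof}
Let $\sum_{u\in E}a_uT^u$ be the annihilator, with support $E$. Put
\[
f_n=\sum_{u\in E}a_uT^{nu},\qquad
M=\max_g|\eta_g|\sum_{u\in E}|a_u|,\qquad r=M!.
\]
Suppose that $f_n\eta=0$ and that $p>M$ is prime. Since
$f_{np}\equiv f_n^{\,p}\pmod p$, the values of $f_{np}\eta$ are multiples
of $p$. They are at most $M$ in absolute value, so $f_{np}\eta=0$. All
prime factors of $1+jr$ exceed $M$, and therefore $f_{1+jr}\eta=0$ for
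every $j\ge0$.

Fix $u_0\in E$ and expand
$Q(t)=\prod_{u\in E\setminus\{u_0\}}(t-T^{ru})=\sum_jQ_jt^j$, with
$Q_j\in R$. Then $\eta$ is annihilated by
\[
\sum_jQ_jf_{1+jr}=\sum_{u\in E}a_uT^uQ(T^{ru})
=a_{u_0}T^{u_0}\prod_{u\in E\setminus\{u_0\}}(T^{ru_0}-T^{ru}).
\]
Up to a unit of $R$, this is a product of polynomials $T^{nv}-1$ with $v$
primitive and $n\ge1$. Finally,
$T^{nv}-1=\prod_{\lambda^n=1}(T^v-\lambda)$.
\end{proof}

\begin{lemma}\label{lem:divisor}
Let $\eta$ be finitary, and let $\varphi=b_1\cdots b_m$ be a product of as
few binomials as possible such that $\varphi\eta$ is fully periodic. If
$f\in R$ and $f\eta$ is fully periodic, then $\varphi$ divides $f$.
\end{lemma}

\begin{proof}
It is enough to show that if $f=b_1\cdots b_{i-1}f'$, with $1\le i\le m$,
then $b_i$ divides $f'$. By minimality, $x=(\varphi/b_i)\eta$ is not fully
periodic, whereas $b_ix=\varphi\eta$ and $f'x=b_{i+1}\cdots b_mf\eta$ are.
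Write $b_i=T^v-\lambda$ and $f'=b_iq+r(T^{v'})$ as in
\eqref{eq:division}. Then $r(T^{v'})x$ is fully periodic. If $r$ were
non-zero, Lemma~\ref{lem:recurrence} would give $x$ a period along $v'$ as
well as one along $v$. Hence $r=0$.
\end{proof}

\section{Proof of the product theorem}
\label{sec:product}

The mechanism can be seen when $\eta$ is the indicator of the two lines
$i=j$ and $i+j=1$. They have no common lattice point, but a small shift
makes them meet: $\eta\odot T^{(1,0)}\eta$ is the indicator of
$\{(0,0),(0,1)\}$, which has no non-zero annihilator. The next lemma finds
such a shift in general.

\begin{lemma}\label{lem:product}
Let $v,w\in\Z^2$ be linearly independent, and let
$\lambda,\mu\in\C^*$. Suppose that $x,y\in\C^{\Z^2}$ satisfy
$\Ann(x)=(T^v-\lambda)$ and $\Ann(y)=(T^w-\mu)$. Then
$\Ann(x\odot T^sy)=\{0\}$ for some $s$ in the parallelogram
$\Pi=([0,v]+[0,w])\cap\Z^2$.
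\end{lemma}

\begin{proof}
Suppose not. Multiplying finitely many annihilators, we obtain a non-zero
$f=\sum_ua_uT^u$ that annihilates $x\odot T^sy$ for every $s\in\Pi$. We have
$\Z^2=\Pi+\Z v+\Z w$ and
\[
x\odot T^{s+iv+jw}y=\lambda^{-i}\mu^j\,T^{iv}(x\odot T^sy),
\]
so $f$ annihilates $x\odot T^sy$ for every $s\in\Z^2$. In other words,
\begin{equation}\label{eq:bilinear}
\sum_u a_u\,x_{g+u}\,y_{g'+u}=0\qquad\text{for all }g,g'\in\Z^2.
\end{equation}

A \emph{character} is a homomorphism $\chi\colon\Z^2\to\C^*$. Evaluation at
$\chi$ is the ring homomorphism $R\to\C$ given by $T^u\mapsto\chi(u)$. Let
$\chi,\chi'$ be characters with $\chi(v)=\lambda$ and $\chi'(w)=\mu$. For
fixed $g'$, equation \eqref{eq:bilinear} says that $\sum_ua_uy_{g'+u}T^u$
annihilates $x$. This polynomial is then a multiple of $T^v-\lambda$, so it
vanishes at $\chi$:
\[
\sum_ua_u\,\chi(u)\,y_{g'+u}=0\qquad\text{for all }g'\in\Z^2.
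\]
This says in turn that $\sum_ua_u\chi(u)T^u$ annihilates $y$. It is then a
multiple of $T^w-\mu$, so it vanishes at $\chi'$. That is, $f$ vanishes at
$\chi\chi'$.

Every character $\theta$ is such a product. Indeed, since $v$ and $w$ are
independent, there is a linear map $L\colon\mathbb R^2\to\C$ with
$e^{L(v)}=\lambda$ and $e^{L(w)}=\theta(w)/\mu$; take $\chi=e^L$ and
$\chi'=\theta/\chi$. So the Laurent polynomial $f$ vanishes on all of
$(\C^*)^2$, which contradicts $f\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
By Lemma~\ref{lem:KS}, some product of binomials sends $\eta$ to a fully
periodic configuration. Let $\varphi=b_1\cdots b_m$ be one with the fewest
factors. Then (i) holds by Lemma~\ref{lem:divisor}.

If $\varphi$ were a Laurent polynomial in a single $T^v$, then $\eta$ would
be periodic by Lemma~\ref{lem:recurrence}. So we may number the factors in
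such a way that $b_1=T^v-\lambda$ and $b_2=T^w-\mu$, with $v$ and $w$
linearly independent. Put
\[
\psi=b_3\cdots b_m,\qquad \vartheta=\psi\eta,\qquad
\xi_s=(b_2\vartheta)\odot T^s\vartheta\quad(s\in\Pi),
\]
with $\Pi$ as in Lemma~\ref{lem:product}. By \eqref{eq:newton}, both
$b_2\psi$ and $T^s\psi$ are supported in
$[0,v]+[0,w]+\Newt(\psi)=\Newt(\varphi)$. Hence every $\xi_s$ satisfies
(ii), and we must find one that satisfies (iii).

Since $b_1b_2\vartheta$ is fully periodic, Lemma~\ref{lem:recurrence}
gives $N\ge1$ such that $h=Nv$ is a period of $b_2\vartheta$ and $h'=Nw$ is
a period of $b_1\vartheta$. Passing to a multiple of $N$, we may assume
that $\mu^N=1$. Set
\[
x=(T^{h'}-1)\,b_2\vartheta,\qquad y=(T^h-1)\,\vartheta .
\]
The choice of $h$ and $h'$ gives $b_1x=0$ and $b_2y=0$. In particular,
$T^{h'}y=\mu^Ny=y$.

We claim that $\Ann(x)=(b_1)$ and $\Ann(y)=(b_2)$. If $fx=0$, then
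$\varphi$ divides $f(T^{h'}-1)b_2\psi$ by (i), so $b_1$ divides
$f(T^{h'}-1)$. By Subsection~\ref{subsec:binomials}, $b_1$ is prime and
does not divide $T^{h'}-1$, so it divides $f$. Likewise, if $fy=0$, then
$b_1b_2$ divides $f(T^h-1)$, and so $b_2$ divides $f$. This proves the
claim, and Lemma~\ref{lem:product} provides $s\in\Pi$ with
$\Ann(x\odot T^sy)=\{0\}$.

Finally, as $T^h$ fixes $b_2\vartheta$ and $T^{h'}$ fixes $y$,
\[
(T^{h'}-1)(T^h-1)\,\xi_s
=(T^{h'}-1)\bigl((b_2\vartheta)\odot T^sy\bigr)
=x\odot T^sy .
\]
Every annihilator of $\xi_s$ therefore annihilates $x\odot T^sy$, and
$\xi=\xi_s$ satisfies (iii).
\end{proof}

\section{Proof of the main theorem}
\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Relabel the letters so that $\mathcal A\subset\Z$, and suppose that $\eta$
is non-periodic with $P_\eta(\mathcal S)\le|\mathcal S|$. Let $W$ be the
space of those $z\in\C^{\Z^2}$ for which $z_g$ depends only on the pattern
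$(T^g\eta)|_{\mathcal S}$. An element of $W$ amounts to one complex number
for each pattern, so
\[
\dim W=P_\eta(\mathcal S).
\]

The constant configuration $\mathbf 1$ and the translates $T^u\eta$,
$u\in\mathcal S$, are $|\mathcal S|+1$ integer-valued elements of $W$. They
must satisfy a non-trivial linear relation over $\Z$. Thus $f\eta$ is
constant for some non-zero $f$ with integer coefficients, and
$(T^{(1,0)}-1)f$ annihilates $\eta$. Let $\varphi$ and $\xi$ be given by
Theorem~\ref{thm:product}, and put
\[
\mathcal D=\{u\in\Z^2:\ u+\Newt(\varphi)\subset\Conv(\mathcal S)\}.
\]
This set is finite, and may be empty. For $u\in\mathcal D$, the lattice
points of $u+\Newt(\varphi)$ belong to $\mathcal S$, because $\mathcal S$
is convex. Hence $T^u\xi\in W$, by Theorem~\ref{thm:product}(ii). Writing
$R_E$ for the space of polynomials supported in a set $E$, we obtain a
linear map
\[
\Lambda\colon\ \C\oplus R_{\mathcal S}\oplus R_{\mathcal D}\longrightarrow W,
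\qquad
\Lambda(a,f,q)=a\mathbf 1+f\eta+q\xi .
\]

Suppose that $\Lambda(a,f,q)=0$, and let $e$ be a period of $\varphi\eta$.
The non-zero polynomial $(T^e-1)\varphi$ annihilates $\mathbf 1$ and
$\eta$, and so it annihilates $q\xi$. By Theorem~\ref{thm:product}(iii),
$q=0$. Then $f\eta=-a\mathbf 1$ is fully periodic, so $f=\varphi f'$ for
some $f'\in R$, by Theorem~\ref{thm:product}(i). From \eqref{eq:newton} we
get
\[
\Supp(f')+\Newt(\varphi)\subset\Newt(f)\subset\Conv(\mathcal S),
\]
that is, $f'\in R_{\mathcal D}$. The triple $(a,f,q)$ is determined by
$f'$, so $\dim\ker\Lambda\le|\mathcal D|$. Consequently,
\[
P_\eta(\mathcal S)=\dim W\ \ge\
\bigl(1+|\mathcal S|+|\mathcal D|\bigr)-|\mathcal D|=|\mathcal S|+1,
\]
a contradiction.
\end{proof}

The modular structure theorem of \cite{CG} concerns non-periodic
configurations with $P_\eta(\mathcal S)\le|\mathcal S|$ for some convex
$\mathcal S$. By Theorem~\ref{thm:main} there are none, so that theorem
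follows as well, vacuously.

\begin{thebibliography}{99}

\bibitem{Colle} C.~F.~Colle, \emph{On periodic decompositions, one-sided
nonexpansive directions and Nivat's conjecture}, arXiv:1909.08195.

\bibitem{CG} C.~F.~Colle and E.~Garibaldi, \emph{A modular structure
theorem for minimal periodic decompositions and periodicity of
configurations with $P_\eta(4,n)\le4n$}, arXiv:2606.10193 (2026).

\bibitem{CK15} V.~Cyr and B.~Kra, \emph{Nonexpansive $\Z^2$-subdynamics and
Nivat's conjecture}, Trans. Amer. Math. Soc. \textbf{367} (2015),
6487--6537.

\bibitem{CK16} V.~Cyr and B.~Kra, \emph{Complexity of short rectangles and
periodicity}, European J. Combin. \textbf{52} (2016), 146--173.

\bibitem{EKM} C.~Epifanio, M.~Koskas and F.~Mignosi, \emph{On a conjecture
on bidimensional words}, Theoret. Comput. Sci. \textbf{299} (2003),
123--150.

\bibitem{Ilin} V.~Ilin, \emph{Lean Pool: an AI-maintained archive of
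formalized mathematics}, arXiv:2609.25199 (2026).

\bibitem{KS} J.~Kari and M.~Szabados, \emph{An algebraic geometric approach
to Nivat's conjecture}, Inform. and Comput. \textbf{271} (2020), 104481;
arXiv:1605.05929.

\bibitem{MH} M.~Morse and G.~A.~Hedlund, \emph{Symbolic dynamics}, Amer. J.
Math. \textbf{60} (1938), 815--866.

\bibitem{Nivat} M.~Nivat, invited lecture, ICALP, Bologna, 1997.

\bibitem{QZ} A.~Quas and L.~Zamboni, \emph{Periodicity and local
complexity}, Theoret. Comput. Sci. \textbf{319} (2004), 229--240.

\bibitem{ST00} J.~W.~Sander and R.~Tijdeman, \emph{The complexity of
functions on lattices}, Theoret. Comput. Sci. \textbf{246} (2000),
195--225.

\bibitem{ST02} J.~W.~Sander and R.~Tijdeman, \emph{The rectangle complexity
of functions on two-dimensional lattices}, Theoret. Comput. Sci.
\textbf{270} (2002), 857--863.

\bibitem{Sz} M.~Szabados, \emph{Nivat's conjecture holds for sums of two
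periodic configurations}, SOFSEM 2018; arXiv:1710.05360.

\bibitem{PCN} \emph{Pattern complexity and Nivat's conjecture},
AI-generated manuscript (2026), companion to project no.~128 in
\cite{Ilin}.

\bibitem{CNC} \emph{The convex Nivat conjecture}, manuscript (2026). Cited
from memory; bibliographic details not verified.

\end{thebibliography}

\end{document}
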